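\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fL}{\mathfrak L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{\Large\textbf{The True Self-avoiding Walk with Site Repulsion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
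The known scaling limits of one-dimensional self-repelling walks rest on a Markov property of their local time profiles. This property fails for the discrete-time rule of Amit, Parisi and Peliti, in which the walk is repelled by its local times on sites. We study this rule with an arbitrary positive holding probability, starting from zero local times. For every sufficiently small fixed repulsion strength, we prove that the walk is recurrent, that its mean square displacement is asymptotic to a constant times $n^{4/3}$, and that it converges, together with its local times, to the true self-repelling motion of T\'oth and Werner. The proof uses no explicit invariant measure. Its main step shows that the order of the visits to neighbouring sites is an almost local function of the driving noise.
\end{abstract}

{\bf Classification}. 60F17, 60J55, 60K35.

{\bf Keywords}. True self-avoiding walk, site repulsion, true self-repelling motion, Ray--Knight theorems, disagreement percolation.

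\section{Introduction}

Fix $p\in[0,1)$ and $\beta>0$, and put $q=(1-p)/2$. Let $\mu$ be the step distribution with $\mu(0)=p$ and $\mu(\pm1)=q$. For a path $(X_n)_{n\ge0}$ on $\Z$ with $X_0=0$, write
$$L_n(x):=\#\{0\le j\le n:\,X_j=x\}$$
for its local time at the site $x$. The \emph{true self-avoiding walk with site repulsion} is defined by
\begin{equation}\label{eq:model}
\PP(X_{n+1}=y\mid X_0,\dots,X_n)=\frac{\mu(y-X_n)\,e^{-\beta L_n(y)}}{\sum_{y'}\mu(y'-X_n)\,e^{-\beta L_n(y')}}.
\end{equation}
Amit, Parisi and Peliti~\cite{APP} introduced this rule in 1983, with $p=0$. The displacement was predicted to be of order $n^{2/3}$~\cite{Pie,PP}. The rigorous theory has been developed for modified rules:
\begin{itemize}[itemsep=0pt,left=4pt]
\item T\'oth~\cite{Toth95} moved the local times from sites to edges and proved a Ray--Knight theorem. T\'oth and Werner~\cite{TW} constructed the expected limit, the true self-repelling motion (TSRM). Convergence to it was proved by Newman and Ravishankar~\cite{NR} for a related lattice model, and by Kosygina and Peterson~\cite{KP} for T\'oth's walk.
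\item T\'oth and Vet\H{o}~\cite{TV} kept the sites and passed to continuous time, with jump rates chosen so that different edges evolve independently.
\item For polynomial weights on edges~\cite{Toth96}, Yu~\cite{Yu} proved a joint Ray--Knight theorem and constructed the limit from a flow of local time profiles. Kosygina, Mar\^ech\'e, Mountford and Peterson~\cite{KMMP} proved convergence, through a general theorem which turns joint Ray--Knight theorems into functional limit theorems.
\end{itemize}

In each of these models the walk decomposes into independent processes attached to sites or edges, and a suitable local time profile is a Markov chain in space. As T\'oth and Vet\H{o} explain~\cite[Section~1.1]{TV}, this is false for~\eqref{eq:model}, and they list its scaling limit as open. To our knowledge even recurrence was unknown, for all $p$ and $\beta$. The same obstacle lies behind the question of Erschler, T\'oth and Werner~\cite{ETW} whether the TSRM limit is stable under changes of the microscopic rule. Without such a decomposition, Tarr\`es, T\'oth and Valk\'o~\cite{TTV} obtained non-matching superdiffusive bounds for Brownian polymers started from an explicit stationary environment.

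\medskip

We determine the scaling limit of~\eqref{eq:model} for every $p>0$ and weak repulsion. First we recall the limit. Let $\HH:=\R\times(0,\infty)$.

\begin{theorem}[\cite{TW}; see also {\cite[Section~2.1]{KP}}]\label{thm:TW}
The TSRM $(\fX_t)_{t\ge0}$ is a continuous process started at $0$, with a jointly continuous occupation density $\fL(t,y)$. For $z=(x,h)\in\HH$, the time $\ft_z:=\inf\{t:\fL(t,x)>h\}$ is finite, and the curves $\Lambda_z:=\fL(\ft_z,\cdot)$ have the following properties.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item The forward branches $(\Lambda_{x,h}(y))_{y\ge x}$ from finitely many points are coalescing standard Brownian motions, independent until they meet. They are reflected at $0$ for $y<0$ and absorbed at $0$ for $y\ge0$.
\item The backward branches have the mirror image of this law. For $y<x$, almost surely, $\Lambda_{x,h}(y)=\sup\{h'>0:\Lambda_{y,h'}(x)<h\}$, where $\sup\varnothing=0$.
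\end{enumerate}
\end{theorem}

Given $\sigma,N>0$ and $z=(x,h)\in\HH$, let $T^N_z$ be the time of the $\lceil\sigma\sqrt N h\rceil$-th visit of the walk to $\lfloor Nx\rfloor$, and set
$$\Lambda^N_z(y):=\frac{L_{T^N_z}(\lfloor Ny\rfloor)}{\sigma\sqrt N},\qquad y\in\R.$$

\begin{theorem}[Joint Ray--Knight]\label{thm:RK}
For every $p\in(0,1)$ there is $\beta_0>0$ such that the following holds for $0<\beta\le\beta_0$. The walk~\eqref{eq:model} almost surely visits every site infinitely often. Moreover, there is $\sigma=\sigma(p,\beta)\in(0,\infty)$ such that, for any $z_1,\dots,z_j\in\HH$, the profiles $(\Lambda^N_{z_i})_{i\le j}$ converge jointly in law to $(\Lambda_{z_i})_{i\le j}$ in the uniform norm as $N\to\infty$.
\end{theorem}

\begin{theorem}[Scaling limit]\label{thm:main}
Let $p,\beta,\sigma$ be as in Theorem~\ref{thm:RK}, and put $N=(n/\sigma)^{2/3}$. As $n\to\infty$,
$$\left(\frac{X_{\lfloor nt\rfloor}}{N},\ \frac{L_{\lfloor nt\rfloor}(\lfloor Ny\rfloor)}{\sigma\sqrt N}\right)\ \Longrightarrow\ \bigl(\fX_t,\ \fL(t,y)\bigr),$$
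uniformly on compact sets of $(t,y)$. For every $r>0$,
$$\E|X_n|^r\sim(n/\sigma)^{2r/3}\,\E|\fX_1|^r.$$
\end{theorem}

The parameter $\beta$ stays fixed as $n\to\infty$. The law of $\fX_1$ is known explicitly~\cite{DT}. The constant $\sigma$ is defined in Proposition~\ref{prop:variance}, and we have no formula for it.

These theorems fall short of the full prediction in two respects: $\beta$ must be small in terms of $p$, and the periodic case $p=0$ is not covered. Holding steps add local time, so they are more than a time change. When $p=0$ the alternating sum $\sum_x(-1)^xL_n(x)$ stays bounded. This conservation law is absent for $p>0$, and the contraction on which our proof rests has a rate proportional to $p$.

\medskip

We now describe the proof. Represent the $k$-th visit to $x$ by the point $(x,k)\in\Z^2$, and let the step taken there be decided by an independent uniform variable attached to this point, as in the stack construction of Diaconis and Fulton~\cite{DF}. Let $f_x(k)$ be the local time of $x+1$ at this visit. Every local time profile is an orbit of the monotone maps $f_x$ and their mirror images, so these maps form a discrete version of the flows in~\cite{TW,Yu}.

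Between two visits to $x$ the walk may travel very far. We show that $f_x(k)$ is nevertheless determined, up to a very small error, by the variables near $(x,k)$. Two walks driven by the same variables differ, across each edge, by an integer which we call the charge. It measures the shift between the ways in which they pair right steps with left steps. A charge decays at a rate proportional to $1-q$ and creates charge on the neighbouring edges at a rate proportional to $q$. The difference of these two numbers is $p$. We turn this into a contraction which holds simultaneously for all boundary conditions, by means of a bounding chain in the sense of Huber~\cite{Hub}. Regions with large local time gradients, where the contraction fails, are handled by disagreement percolation in the spirit of van den Berg and Maes~\cite{BM}.

It follows that at large heights the maps $f_x$ form a stationary, weakly dependent field which has forgotten where the walk started. The field is therefore reflection symmetric, and its orbits have no drift. We prove that they converge to coalescing Brownian motions; for independent monotone maps, results of this type are due to Norris and Turner~\cite{NT}. The final passage from profiles and their merging points to the path follows the idea of~\cite{NR,KP,KMMP}, and we give a short direct argument for it.

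\paragraph{Notation}
From now on $p\in(0,1)$ and $\beta\le\beta_0(p)$. We call $x$ the \emph{column} and $k$ the \emph{height} of the point $(x,k)$. Constants $C,c>0$ may change from line to line. They depend on $p$ and $\beta$ in Sections~\ref{sec:flow}--\ref{sec:RK}, and only on $p$ in Section~\ref{sec:locality} and Appendix~\ref{app:grad}. A quantity is \emph{negligible} in $n$ if it is $O(n^{-A})$ for every $A$. The \emph{projection} of a site on an interval is the nearest point of that interval. Integer parts are sometimes omitted.

\paragraph{Structure of the paper}
Section~\ref{sec:flow} introduces the flow and states its locality, Proposition~\ref{prop:local}. Section~\ref{sec:scaling} derives the scaling limit of the flow, and Section~\ref{sec:RK} proves Theorems~\ref{thm:RK} and~\ref{thm:main}. Locality is proved in Section~\ref{sec:locality}, using the gradient estimates of Appendix~\ref{app:grad}.

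\section{The local time flow}\label{sec:flow}

\subsection{Runs and locality}

Let $(U_z)_{z\in\Z^2}$ be independent and uniform on $[0,1]$. We call this family the \emph{noise}. For $a,b\in\Z\cup\{-\infty\}$, set
$$\pi^-(a,b):=\frac{qe^{\beta a}}{qe^{\beta a}+p+qe^{\beta b}},\qquad \pi^+(a,b):=\frac{qe^{\beta b}}{qe^{\beta a}+p+qe^{\beta b}}.$$

\begin{definition}
A \emph{run} is specified by a finite interval $I\subset\Z$, a \emph{floor} $h\in\Z$ and a starting site in $I$. It is the following walk. The local time of a site of $I$ is $h$ plus the number of visits to it so far, and sites outside $I$ have local time $+\infty$. When the walk is at $x$ and the local time there is $k$, we say that it makes the \emph{visit} $z=(x,k)$. Let $f_x(k)$ and $f^*_x(k)$ be the local times of $x+1$ and $x-1$ at this moment. The \emph{data} at $z$ are
$$a(z):=k-f^*_x(k),\qquad b(z):=k-f_x(k).$$
The walk steps left if $U_z<\pi^-(a(z),b(z))$, steps right if $U_z>1-\pi^+(a(z),b(z))$, and holds otherwise.
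\end{definition}

We realize $X$ by the same rule on $I=\Z$, with floor $0$ and starting site $0$. If a site is visited infinitely often, then so are its neighbours in $I$, by the conditional Borel--Cantelli lemma. There are countably many runs, so we may assume that every run makes every visit above its floor. We say that a run has a \emph{gradient} $D$ at $(x,k)$ if, at some time, the local time of $x$ equals $k$ and differs by $D$ in absolute value from that of a neighbour in $I$.

The maps $f_x$ and $f^*_x$ are nondecreasing. Put $f_x(h)=f^*_x(h)=h$, and for $x\le y$ define
$$F_{x,y}:=f_{y-1}\circ\dots\circ f_x,\qquad F^*_{y,x}:=f^*_{x+1}\circ\dots\circ f^*_y.$$
When the walk is to the left of $y$, it has not visited $y$ since its last visit to $y-1$. By induction, $F_{x,y}(k)$ is the local time of $y$ at the visit $(x,k)$. Likewise $F^*_{y,x}(m)$ is the local time of $x$ at the visit $(y,m)$. We call $y\mapsto F_{x,y}(k)$ the \emph{line} from $(x,k)$, and define \emph{backward lines} using $F^*$. For $x<y$ and $k,m>h$,
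\begin{equation}\label{eq:dual}
F_{x,y}(k)\ge m\quad\Longleftrightarrow\quad F^*_{y,x}(m)<k,
\end{equation}
since both sides say that the visit $(y,m)$ precedes the visit $(x,k)$.

The next proposition is the main estimate of the paper, and the only place where $\beta$ has to be small. Its proof is deferred to Section~\ref{sec:locality}.

\begin{proposition}[Locality]\label{prop:local}
For every $z=(x,k)$ and $r\ge1$, the following hold with probability at least $1-Ce^{-cr}$.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item No run has a gradient larger than $r$ at $z$.
\item Any two runs whose intervals contain $[x-r,x+r]$ and whose floors are at most $k-r$ have the same data at $z$.
\item If $k\ge1$, the same is true of any two runs with floor $0$ whose intervals contain $[x-r,x+r]$ and whose starting sites have the same projection on this interval.
\end{enumerate}
\end{proposition}

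We also need a finite energy property, which allows us to suppress crossings of an edge without changing what happens to its left.

\begin{lemma}\label{lem:energy}
Fix a run, an interior site $x$, a height $k$ above the floor, and $d,M\ge1$. Let $\Gamma$ be the chronological list of visits to the columns $\le x$, up to the visit $(x,k+d)$. Let $E$ be an event determined by $\Gamma$ and $b(x,k)$, on which $b(x,k)\le M$ and $a(x,j)\le M$ for $k\le j<k+d$. Then
$$\PP\bigl(E\cap\{f_x(k+d)=f_x(k)\}\bigr)\ge c(d,M)\,\PP(E).$$
\end{lemma}

\begin{proof}
Condition on the run up to the visit $(x,k)$, and fix a continuation of $\Gamma$ compatible with $E$. It prescribes the steps from the columns $<x$, the values $a_j=a(x,j)$, and the set $S$ of those $j\in[k,k+d)$ for which the step from $(x,j)$ goes left. The product $\Pi$ of the probabilities of the prescribed steps from the columns $<x$ depends only on $\Gamma$. The continuation has probability at most $\Pi\prod_{j\in S}\pi^-(a_j,-\infty)$.

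One way to realize it is to hold at $(x,j)$ for every $j\notin S$. Then $x+1$ is not visited, and $b(x,j)\le M+d$ throughout. Hence each of these holding steps has probability at least $c$, and each left step from $(x,j)$ has probability at least $c\,\pi^-(a_j,-\infty)$, with $c=c(d,M)$.
\end{proof}

\subsection{Basic facts about the flow}

Consider the runs on $[-M,M]$ started at $0$, with floor $-M$ and with floor $0$. By Proposition~\ref{prop:local}, in both cases the data at any given visit are almost surely constant for large $M$. In Sections~\ref{sec:flow}--\ref{sec:RK} we henceforth write $f,f^*,F,F^*$ for the limit with floor $-M$, the \emph{bulk flow}. We write $f^\circ,F^\circ$ for the limit with floor $0$, which will turn out to be the flow of $X$.

Monotonicity and~\eqref{eq:dual} pass to the limit. The bulk flow does not depend on the choice of approximating runs, so its law is invariant under translations of $\Z^2$. The laws of both flows are invariant under the reflection $x\mapsto-x$, which exchanges lines and backward lines. By Proposition~\ref{prop:local}(ii),
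\begin{equation}\label{eq:agree}
\PP\bigl(f^\circ_x(k)\ne f_x(k)\bigr)\le Ce^{-ck}.
\end{equation}

\begin{lemma}\label{lem:approx}
For either flow, each point $z$ and each $r\ge0$, there is a function of $(U_{z'})_{\|z'-z\|_\infty\le r}$, the \emph{$r$-local approximation}, such that with probability at least $1-Ce^{-c\sqrt r}$ the data at $z$ are equal to it and bounded by $r$. For the bulk flow these functions can be taken to be translates of one another.
\end{lemma}

\begin{proof}
Let $z=(x,k)$ and $j=\lfloor\sqrt r\rfloor$. Use the run on $[x-j,x+j]$ with floor $k-j$, started at $x$. For $f^\circ$ and $k<j$, use instead floor $0$ and start at the projection of $0$. With the required probability, this run has the correct data at $z$. By Proposition~\ref{prop:local}(i) and a union bound, we may also assume that its local times at the visit $z$ are all at most $k+j^2$. It has then used only the permitted variables.
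\end{proof}

We use this lemma in two ways. First, fix a box of size polynomial in $n$, and let $s$ be a positive power of $n$. Outside a negligible event, all data in the box are bounded by $s$ and equal to their $s$-local approximations.

Second, fix $(x,k)$ and $s\ge1$, and write $s_y=s+|y-x|$. Call the \emph{cone at $(x,k)$} good if, at every $(y,j)$ with $|j-k|\le5s_y^2$, the data are bounded by $s_y$ and equal to their $\lfloor s_y/3\rfloor$-local approximation. A union bound gives
\begin{equation}\label{eq:cone}
\PP(\text{the cone is not good})\le Ce^{-c\sqrt s}.
\end{equation}
If the cone is good, a line or backward line started in column $x$ within distance $4s^2$ of $k$ stays in the cone forever, and it moves by at most $2s^2$ in its first $s$ steps.

The following lemma replaces the strong Markov property.

\begin{lemma}[Restart]\label{lem:restart}
Let $s=\lceil n^{0.01}\rceil$. Fix one or two lines of $f$ or $f^\circ$ started at given points in the columns $[x,x+n]$, and let $Y$ be one of them. Let $\tau\in[x,x+n]\cup\{\infty\}$ be a stopping time for these lines. For each $(t,k)$, let $E(t,k)$ be an event determined by at most four lines started at given points of column $t+3s$. Then
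$$\PP\bigl(\tau<\infty,\ E(\tau,Y_\tau)\bigr)\le\sup_{t,k}\PP(E(t,k))+C/n.$$
\end{lemma}

\begin{proof}
Outside a negligible event, $(\tau,Y_\tau)$ takes one of polynomially many values. Each event $\{\tau=t,Y_t=k\}$ differs negligibly from an event depending on the noise in the columns $\le t+s$. By~\eqref{eq:cone}, each $E(t,k)$ differs negligibly from an event depending on the columns $\ge t+2s$. Use independence and sum over $(t,k)$.
\end{proof}

\section{Scaling limit of the flow}\label{sec:scaling}

\subsection{A single line}

Let $Z_m:=F_{0,m}(0)+\frac12$ for $m\ge1$. By~\eqref{eq:dual} and the invariances of the bulk flow,
$$\PP(F_{0,m}(0)\ge j)=\PP(F^*_{m,0}(j)<0)=\PP(F_{0,m}(0)\le-j-1).$$
Thus \emph{$Z_m$ is symmetric}. We first show that its law is approximately additive in $m$.

\begin{lemma}\label{lem:split}
Let $S$ be a sum of independent copies of $Z_{m_1},\dots,Z_{m_j}$, and let $m=\sum m_i$. For all $s\ge1$ and $y\in\R$,
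$$\PP(S\ge y+9js^2)-Cje^{-c\sqrt s}\le\PP(Z_m\ge y)\le\PP(S\ge y-9js^2)+Cje^{-c\sqrt s}.$$
\end{lemma}

\begin{proof}
By symmetry and induction it suffices to prove the first inequality for $j=2$, with shift $9s^2$. Let $F^-$ be the bulk flow obtained by resampling the noise in the columns $>0$, and let $F^+$ be obtained by resampling the columns $\le0$. These two flows are independent.

Suppose that the cone at $(0,t)$ is good for all three flows. The $F^+$-line from $(0,t-4s^2)$ stays weakly below the $F$-line from $(0,t)$ up to column $s$. From there on it is itself an $F$-line, so it stays weakly below forever. In the same way, the backward $F^-$-line from $(0,t+4s^2)$ stays weakly above the backward $F$-line from $(0,t)$. With $u=t+4s^2$, duality gives
\begin{equation}\label{eq:glue}
F^-_{-m_1,0}(0)\ge u\quad\Longrightarrow\quad F_{-m_1,0}(0)\ge t\quad\Longrightarrow\quad F_{-m_1,m_2}(0)\ge F^+_{0,m_2}(u-8s^2).
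\end{equation}
Let $u_1,\dots,u_J$ be the quantiles of $V:=F^-_{-m_1,0}(0)$ of orders $i/(J+1)$. Let $V'$ be the largest $u_i\le V$, or $-\infty$ if there is none. Then $\PP(V'\ge y)\ge\PP(V\ge y)-1/J$ for all $y$. Outside an event of probability $CJe^{-c\sqrt s}$, we may apply~\eqref{eq:glue} with $u=V'$. The displacement of the $F^+$-line appearing there is independent of $V'$ and has the law of $Z_{m_2}-\frac12$. Taking $J=\lceil e^{c\sqrt s/2}\rceil$ proves the claim.
\end{proof}

\begin{lemma}\label{lem:range}
$\PP(\max_{j\le m}|Z_j|>m^{0.7})$ is negligible in $m$.
\end{lemma}

\begin{proof}
Split $j$ into $O(m^{2/3})$ pieces of length at most $m^{1/3}$, and apply Lemma~\ref{lem:split} with $s=m^{0.01}$. The shift is $O(m^{0.69})$. The summands are symmetric and, outside a negligible event, bounded by $2sm^{1/3}$. Hoeffding's inequality concludes the proof.
\end{proof}

The next argument combines finite energy with a density count, as is customary in proofs of coalescence (see, e.g.,~\cite{LN}).

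\begin{lemma}\label{lem:density}
$\varrho_m:=\PP(F_{0,m}(0)\ne F_{0,m}(1))$ tends to $0$, and $\max_y\PP(Z_m=y)\le\varrho_m$.
\end{lemma}

\begin{proof}
Let $\Xi_m:=F_{-m,0}(\Z)$. By~\eqref{eq:dual}, $k\in\Xi_m$ if and only if $F^*_{0,-m}(k)<F^*_{0,-m}(k+1)$. Hence $\PP(k\in\Xi_m)=\varrho_m$, which gives the second claim. The set $f_0(\Xi_m)$ has density $\varrho_{m+1}$. Count its points in a long interval, and cut the preimage into pieces of length $d$. Since $f_0(k)-k$ is integrable, we obtain
$$\varrho_{m+1}\le\varrho_m-\frac1d\,\PP\bigl(|\Xi_m\cap[1,d]|\ge2,\ f_0(1)=f_0(d+1)\bigr).$$
Suppose that $\varrho:=\inf\varrho_m>0$, and take $d\ge2/\varrho$. Then $\PP(|\Xi_m\cap[1,d]|\ge2)\ge(\varrho d-1)/d\ge\varrho/2$. Intersect this event with the event that the data at $(0,1),\dots,(0,d)$ are at most $M$. For a large $M$ independent of $m$, the intersection has probability at least $\varrho/4$. Lemma~\ref{lem:energy}, applied to the approximating runs, gives $\varrho_{m+1}\le\varrho_m-c$ for all $m$, which is impossible.
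\end{proof}

\begin{proposition}\label{prop:variance}
The limit $\sigma^2:=\lim_m\E[Z_m^2]/m$ exists and lies in $(0,\infty)$.
\end{proposition}

\begin{proof}
Put $v_m=\E Z_m^2=4\int_0^\infty y\,\PP(Z_m\ge y)\,dy$. By~\eqref{eq:cone}, $\PP(|Z_m|>3s^2)\le Ce^{-c\sqrt s}$ for $s\ge m$. We can therefore integrate Lemma~\ref{lem:split} over $y\le(m+n)^3$, with $s$ a small power of $m+n$, and neglect the rest. This gives, for every $\eps>0$,
\begin{equation}\label{eq:add}
\bigl|\sqrt{v_{m+n}}-\sqrt{v_m+v_n}\bigr|\le C_\eps(m+n)^\eps.
\end{equation}
Repeated halving shows that $v_m\le Cm$, and then $v_{m+n}\le v_m+v_n+C(m+n)^{0.6}$. By the de Bruijn--Erd\H{o}s extension of the subadditive lemma~\cite{dBE}, this implies that $v_m/m$ converges.

Suppose that $\sigma=0$. Summing~\eqref{eq:add} along $m,2m,4m,\dots$ gives $\sqrt{v_m}\le C_\eps m^\eps$. We show that this is false. By the Kolmogorov--Rogozin inequality~\cite{Rog}, there is a universal $j$ with the following property: if $Z$ is symmetric and $\PP(Z\ge A)\ge1/4$ for some $A>0$, then a sum of $j$ independent copies of $Z$ is at least $3A$ with probability at least $3/8$. Fix $s$ so that the error term in Lemma~\ref{lem:split} is at most $1/8$. For $A\ge9js^2$ we get
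$$\PP(Z_m\ge A)\ge\tfrac14\quad\Longrightarrow\quad\PP(Z_{jm}\ge2A)\ge\tfrac14.$$
By Lemma~\ref{lem:density}, the left side holds for $A=9js^2$ and some $m$. Iterating gives $\sqrt{v_{j^im}}\ge2^{i-1}A$ for all $i$, a contradiction.
\end{proof}

\subsection{Several lines}

Fix a large $n$, and put $s=\lceil n^{0.01}\rceil$, $m=\lceil n^{0.6}\rceil$ and $\Delta=n^{0.43}$. Let $\hat f$ be the $s$-local approximation of $f$. In a box of polynomial size we may assume, outside a negligible event, that $\hat f=f$ and that lines move by at most $s$ in one step and by at most $\Delta$ within $m$ steps.

Let $\cG_i$ be generated by the noise in the columns $\le im+s$. Let $\Theta_i(k)$ be the displacement of the $\hat f$-line from $(im+3s,k)$ to column $(i+1)m$, set to $0$ if this line leaves $[k-\Delta,k+\Delta]$. The field $\Theta_i$ is $\cG_{i+1}$-measurable and independent of $\cG_i$. The variables $\Theta_i(k)$ have a common law, with mean $O(1)$ and variance $(\sigma^2+o(1))m$. Moreover,
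\begin{equation}\label{eq:indep}
\Theta_i(k)\text{ and }\Theta_i(k')\text{ are independent if }|k-k'|>3\Delta.
\end{equation}
For an $f$-line $Y$ started in column $0$, let $\hat Y$ be the $\hat f$-line from the same point, and define
$$\Theta_i^\pm:=\Theta_i(\hat Y_{im}\pm3s^2),\qquad M_j:=\sum_{i<j}(\Theta^+_i-\E\Theta^+_i).$$
Since $\hat Y_{im}$ is $\cG_i$-measurable, $M$ is a $(\cG_j)$-martingale with i.i.d.\ increments bounded by $2\Delta$.

\begin{lemma}\label{lem:mart}
For fixed $K$, with probability at least $1-C_Kn^{-0.01}$,
$$\max_{t\le Kn}\bigl|Y_t-Y_0-M_{\lfloor t/m\rfloor}\bigr|\le3\Delta.$$
\end{lemma}

\begin{proof}
Outside a negligible event, monotonicity gives
$$\Theta^-_i-3s^2\le Y_{(i+1)m}-Y_{im}\le\Theta^+_i+3s^2.$$
The difference of the two bounds is $O(\Delta)$ and has mean $6s^2$, because $\Theta_i^+$ and $\Theta_i^-$ have the same law. Summed over the $O(n^{0.4})$ blocks, these differences have mean $O(n^{0.42})$. Markov's inequality concludes the proof.
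\end{proof}

We \emph{rescale} a line by dividing columns by $n$ and heights by $\sigma\sqrt n$.

\begin{proposition}\label{prop:bulk}
Rescaled $f$-lines from finitely many points, whose rescaled positions converge and whose columns are nonnegative, converge in law to coalescing standard Brownian motions, uniformly on compact sets. They are asymptotically independent of $\cG_0$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:mart} to each line from the first multiple of $m$ after its starting column. Each rescaled martingale converges to a Brownian motion, since its increments are i.i.d.\ and uniformly small. The predictable covariation of two of them grows by $O(m)$ per block, and by~\eqref{eq:indep} it is constant while the lines are more than $3\Delta$ apart. Hence every subsequential limit consists of Brownian motions in a common filtration, whose covariations are constant while they are apart. The difference of two of them is a continuous martingale which does not change sign, so it is absorbed at $0$. These properties characterize coalescing Brownian motions. The argument is unchanged after conditioning on an event of $\cG_0$ with probability bounded below.
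\end{proof}

\begin{lemma}\label{lem:approach}
Let $D_t$ be the distance between two $f$-lines started in column $0$, or the height of one such line, and let $D_0=h\ge0$. Then
$$\PP\bigl(D_t>n^{0.44}\text{ for all }t\le n\bigr)\le Ch/\sqrt n+Cn^{-0.01}.$$
\end{lemma}

\begin{proof}
We may assume that $h\le\sqrt n$. Let $V_j$ be $h$ plus the corresponding martingale, or difference of martingales, and let $\hat D$ be defined from the $\hat f$-lines. Let $\tau$ be the first $j$ such that $V_j\notin[0,\sqrt n]$, or $\hat D_{jm}\le3\Delta$, or $j=\lfloor n/m\rfloor$. Up to $\tau$, the martingale $V+4\Delta$ lies in $[0,2\sqrt n]$, and by~\eqref{eq:indep} its increments have conditional variance at least $cm$. Optional stopping gives
$$\PP(V_\tau>\sqrt n)\le\frac{h+4\Delta}{\sqrt n},\qquad cm\,\E\tau\le2\sqrt n\,(h+4\Delta).$$
On the event in the statement, outside the exceptional event of Lemma~\ref{lem:mart}, either $V_\tau>\sqrt n$ or $\tau=\lfloor n/m\rfloor$.
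\end{proof}

\subsection{Coalescence and absorption}

To control the position of the walk, we need lines which are close on the diffusive scale to merge exactly.

\begin{proposition}\label{prop:merge}
For every $\eps>0$,
\begin{align}
\limsup_{n\to\infty}\ \PP\bigl(F_{0,n}(0)\ne F_{0,n}(\lfloor\eps\sqrt n\rfloor)\bigr)&\le C\eps,\label{eq:merge}\\
\limsup_{n\to\infty}\ \sup_{x\ge0}\PP\bigl(F^\circ_{x,x+n}(\lfloor\eps\sqrt n\rfloor)>0\bigr)&\le C\eps.\label{eq:absorb}
\end{align}
\end{proposition}

\begin{proof}
For $l\ge0$, put
$$\psi(h,n):=\PP(F_{0,n}(0)\ne F_{0,n}(h)),\qquad\psi_l(h,n):=\sup_{x\ge0}\PP\bigl(F^\circ_{x,x+t}(h)>l\text{ for }0\le t\le n\bigr).$$
Let $\Psi$ be any of these functions. It is nondecreasing in $h$ and nonincreasing in $n$. Stop the lines when their distance, or the height, is first at most $n^{0.44}$. By~\eqref{eq:agree}, an $f^\circ$-line follows the $f$-line until then, so Lemma~\ref{lem:approach} applies in both cases. After $3s$ further steps, we bound the lines by new ones at distance, or height, $n^{0.45}$. Lemma~\ref{lem:restart} yields
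$$\Psi(h,2n+n')\le Ch/\sqrt n+Cn^{-0.01}+\Psi(n^{0.45},n'),$$
with $C$ independent of $l$ and $n'$. Iterate this along $n_0=n$, $n_{i+1}=\lceil n_i^{0.95}\rceil$, until $n_i\le K$. Since $n_i^{0.45}/\sqrt{n_{i+1}}\le n_i^{-0.025}$, we obtain for large $K$ and $n>K$
\begin{equation}\label{eq:descent}
\Psi(h,4n)\le Ch/\sqrt n+CK^{-0.01}+\Psi(K,n).
\end{equation}
By Lemma~\ref{lem:density}, $\psi(K,n)\le K\varrho_n\to0$. This proves~\eqref{eq:merge}.

For~\eqref{eq:absorb} it remains to show that $\psi_0(K,n)\to0$ for fixed $K$. Let $Y_t=F^\circ_{x,x+t}(K)$, and fix a large $l$. Since $\psi_l(l,\cdot)=0$, the bound~\eqref{eq:descent} gives $\limsup_n\psi_l(h,n)\le Cl^{-0.01}$ for every $h$. Also, each $Y_t$ is tight, uniformly in $x$. By monotonicity we can therefore choose $t_1<t_2<\cdots$, independent of $x$, such that $Y$ enters $[0,l]$ during $[t_j,t_{j+1})$ with probability at least $1-Cl^{-0.01}$, for every $j$.

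Next apply Lemma~\ref{lem:energy} in column $x+t$, with $k=1$ and $d=M=l$. The bounds on the data hold automatically, and $f^\circ_{x+t}(1)=0$. Hence
$$\PP(1\le Y_t\le l,\ Y_{t+1}=0)\ge c(l)\,\PP(1\le Y_t\le l).$$
The events on the left are disjoint, so the expected number of $t$ with $1\le Y_t\le l$ is at most $1/c(l)$. If $Y$ is not absorbed by time $t_{2J+1}$, then either it stays above $l$ throughout $J$ of the first $2J$ intervals, or it spends $J$ steps in $[1,l]$. By Markov's inequality,
$$\psi_0(K,t_{2J+1})\le2Cl^{-0.01}+\frac1{c(l)J}.$$
Let $J\to\infty$ and then $l\to\infty$.
\end{proof}

\begin{proposition}\label{prop:half}
In the setting of Proposition~\ref{prop:bulk}, suppose that the limiting heights are positive. Then the rescaled $f^\circ$-lines converge uniformly to the same Brownian motions absorbed at $0$, jointly with their absorption times. For a single line, the convergence is uniform in the starting column $x\ge0$.
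\end{proposition}

\begin{proof}
By~\eqref{eq:agree}, with probability tending to one an $f^\circ$-line agrees with the $f$-line up to the first column $\tau$ in which its height is at most $\eps\sqrt n$. By Lemma~\ref{lem:restart} and~\eqref{eq:absorb}, it is absorbed by column $\tau+\eta n$, except with probability $C\eps/\sqrt\eta+o(1)$. Meanwhile it stays below the $f^\circ$-line from $(\tau+3s,\eta^{1/4}\sqrt n)$. By Lemma~\ref{lem:restart}, Proposition~\ref{prop:bulk} and~\eqref{eq:agree}, the latter stays within a factor $2$ of its initial height for $\eta n$ steps, with probability close to one when $\eta$ is small. Let $n\to\infty$, then $\eps\to0$, and then $\eta\to0$. All these estimates are uniform in the starting column.
\end{proof}

\section{Joint Ray--Knight theorem and convergence of the walk}\label{sec:RK}

\begin{proof}[Proof of Theorem~\ref{thm:RK}]
By~\eqref{eq:absorb} and symmetry, the line and the backward line of $f^\circ$ from $(0,k)$ are almost surely absorbed. So for large $M$ the run on $[-M,M]$ with floor $0$, started at $0$, makes the visit $(0,k)$ before reaching $\pm M$. Until then it coincides with $X$. Thus $X$ visits $0$, and hence every site, infinitely often, and $f^\circ$ is its flow.

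Let $\cD\subset\HH$ consist of the dyadic points and the given points $z_i$. For $z=(x,h)$, the \emph{outer part} of $\Lambda_z$ or $\Lambda_z^N$ is its restriction to $[x,\infty)$ if $x>0$, its restriction to $(-\infty,x]$ if $x<0$, and the whole curve if $x=0$. By Theorem~\ref{thm:TW}, the outer parts of the curves $\Lambda_z$ form one system of coalescing absorbed Brownian motions on each half-line. The two systems are independent, because the left one is determined by the forward branches on $(-\infty,0]$.

For the walk, the left system is $\cG_0$-measurable on bounded sets, outside a negligible event. Propositions~\ref{prop:bulk} and~\ref{prop:half} and their mirror images therefore show that the outer parts of $\Lambda^N_z$, $z\in\cD$, converge jointly in law, together with their absorption points. By Skorokhod's theorem we may couple copies of the walk with the TSRM so that this convergence is almost sure.

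We claim that, almost surely, for all $z=(x,h)$ and $z'=(x',h')$ in $\cD$,
\begin{equation}\label{eq:order}
\ft_z<\ft_{z'}\quad\Longrightarrow\quad T^N_z<T^N_{z'}\text{ for all large }N.
\end{equation}
This is clear if $x=x'$. If $0\le x<x'$ or $x'<x\le0$, the order of the two times is given by the sign of $\Lambda_z(x')-h'$. This number is almost surely nonzero and is read from an outer part, so the discrete order eventually agrees. The same applies with $z$ and $z'$ exchanged. If $x$ and $x'$ have opposite signs, then $\Lambda_z(0)$ and $\Lambda_{z'}(0)$ are independent and atomless. Some dyadic point $(0,h'')$ then has its time strictly between $\ft_z$ and $\ft_{z'}$, and we use the previous case twice.

By the Borel--Cantelli lemma, for all large $j$, the outer parts from the points of $8^{-j}\Z\times2^{-j}\Z$ in a bounded subset of $\HH$ move by less than $2^{-j}$ within distance $2\cdot8^{-j}$ of their start. Hence, almost surely, for every $y$ the values at $y$ of the outer parts defined in a neighbourhood of $y$ are dense in $(0,\infty)$. Given $z\in\cD$, $y$ and $\eps$, choose two such outer parts with
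$$\Lambda_z(y)-\eps<\Lambda_{z'}(y)<\Lambda_z(y)<\Lambda_{z''}(y)<\Lambda_z(y)+\eps.$$
The lower one is replaced by the zero function if $\Lambda_z(y)=0$. By~\eqref{eq:order}, $\Lambda^N_{z'}\le\Lambda^N_z\le\Lambda^N_{z''}$ for large $N$, so $|\Lambda^N_z-\Lambda_z|\le3\eps$ near $y$. Comparison with a point $(0,h'')$ with $h''$ large shows that the supports of $\Lambda^N_z$ stay bounded. By compactness, $\Lambda^N_z\to\Lambda_z$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the coupling above, with $n=\sigma N^{3/2}$. Integrating the profiles gives $T^N_z/n\to\ft_z$ for all $z\in\cD$. These times are dense in $[0,\infty)$, since in every time interval the local time increases at some dyadic site. Local times are monotone in time and $\fL$ is continuous, so the rescaled local times converge locally uniformly.

\smallskip
\emph{The position.} Fix $z=(x,h)$ and $z'=(x',h')$ in $\cD$, a dyadic $y\ne0$ with $y>\max(x,x')$, and $\eta>0$. We claim that
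\begin{equation}\label{eq:nospike}
\PP\bigl(\Lambda_z(y)=\Lambda_{z'}(y),\ \Lambda^N_z(y+\eta)\ne\Lambda^N_{z'}(y+\eta)\bigr)\longrightarrow0.
\end{equation}
To the right of $\max(x,x')$ the two profiles are rescaled $f^\circ$-lines, so the event grows when $\eta$ decreases. Fix $\kappa,\eps>0$, and apply Lemma~\ref{lem:restart} at the column $\tau=\lfloor Ny\rfloor$.

If the common value $\Lambda_z(y)$ exceeds $\kappa$, then for large $N$ we can bound both lines in column $\tau+3s$ by two lines at rescaled distance $\eps$ and rescaled height at least $\kappa/2$. By~\eqref{eq:agree}, Proposition~\ref{prop:bulk} and~\eqref{eq:merge}, these fail to merge in time with probability at most $C\eps/\sqrt\eta+Ce^{-c\kappa^2/\eta}+o(1)$. If the common value is $0$, then almost surely $y>0$, and both lines are below rescaled height $\eps$ for large $N$. By~\eqref{eq:absorb} they are absorbed in time, except with probability $C\eps/\sqrt\eta+o(1)$. The remaining case has probability at most $\PP(0<\Lambda_z(y)\le\kappa)$. Letting $\eps$, $\eta$ and $\kappa$ tend to $0$ in this order proves~\eqref{eq:nospike}.

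If $\fX<y$ between $\ft_z$ and $\ft_{z'}$, then $\Lambda_z(y)=\Lambda_{z'}(y)$. By~\eqref{eq:nospike}, outside an event of vanishing probability, the walk then does not reach $\lfloor N(y+\eta)\rfloor$ between $T^N_z$ and $T^N_{z'}$. Together with the mirror statement, this shows that the rescaled range of the walk between these times is asymptotically contained in the range of $\fX$ between $\ft_z$ and $\ft_{z'}$. The same holds between time $0$ and $T^N_{(0,h)}$, since the absorption points converge. Now choose finitely many points of $\cD$ whose times, with high probability, cut a given time interval into pieces on which $\fX$ oscillates little. It follows that $X_{\lfloor nt\rfloor}/N\to\fX_t$ locally uniformly, in probability.

\smallskip
\emph{The moments.} Take $N'=\lceil N\rceil$. Let $A_i$ be the event that the $f^\circ$-line from $(2iN',\lceil\sqrt{N}\rceil)$ is absorbed before column $(2i+1)N'$ and that the sum of its heights exceeds $n+1$. By Proposition~\ref{prop:half}, $\PP(A_i)\ge c$ for all $i\ge0$ and large $n$. On $A_i$, the visit at which this line starts occurs after time $n$ and before the walk reaches $(2i+1)N'$. By Lemma~\ref{lem:approx}, the events $A_i$, $i\le n$, differ negligibly from independent events. Hence $\PP(X_n\ge2jN')$ is at most $(1-c)^j$ plus a negligible term. Since $X_n$ is symmetric and $|X_n|\le n$, all moments of $X_n/N$ are bounded, and so they converge.
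\end{proof}

\section{Locality of the flow}\label{sec:locality}

In this section $p$ is fixed, and $o(1)$ refers to $\beta\to0$. The letters $f,f^*$ again denote the maps of a run. We use the scales
$$\ell:=\lceil\log^2(1/\beta)\rceil,\qquad W:=\ell^2,\qquad G:=\lceil\beta^{-3/5}\rceil,\qquad H:=\ell\lceil1/\beta\rceil,\qquad\delta:=\beta^{1/3}.$$
Blocks will have width of order $W$ and height of order $H$, and $G$ will bound the gradients in them. Note that $\ell\sqrt H\ll G\ll H/W$ and $\beta\ell G\ll\delta$.

Two estimates on gradients are proved in Appendix~\ref{app:grad}. Both are deterministic given the noise, and they apply to all runs at once.

\begin{lemma}\label{lem:spike}
There are sets $\mathcal E_D\subset[0,1]$, $D\ge H/4$, of measure at most $e^{-\beta D/2}$, with the following property. If a run has a gradient $D_0\ge H$ at $(x,k)$, then $U_z\in\mathcal E_D$ for some integer $D\ge D_0/4$ and some $z\in[x-2,x+2]\times[k-7D,k+7D]$.
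\end{lemma}

Call a rectangle \emph{typical} if, for every vertical segment $S$ of at most $H$ points in it and every $u\in[0,1]$,
$$\bigl|\#\{z\in S:U_z\le u\}-u|S|\bigr|\le\ell\sqrt H.$$

\begin{lemma}\label{lem:ladder}
Suppose that $[y-W,y+W]\times[k-WH,k+WH]$ is typical. If a run whose interval contains $[y-W,y+W]$ has no gradient $\ge H$ in this rectangle, then it has no gradient $\ge G$ at $(y,k)$.
\end{lemma}

\subsection{Contraction in a block}

Let $B:=[-W,W]\times[-H,4H]$ and $B':=[-2W,2W]\times[-H,2WH]$. A \emph{reference run} is a run on $[-2W,2W]$ with floor $0$. Given a reference run started at $x_0$, a \emph{competitor} is a run whose interval contains $[-2W,2W]$, which has no gradient $\ge G$ in $B$, and which satisfies one of the following:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item its floor is at most $-H$;
\item its floor is $0$, and its starting site has projection $x_0$ on $[-2W,2W]$.
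\end{enumerate}

\begin{proposition}\label{prop:block}
There is an event $\mathcal B$, determined by the noise in $B'$ and of probability at least $1-\beta^{1/4}$, on which the following holds. Suppose that a reference run has no gradient $\ge G$ in $B$ and no gradient $\ge H$ in $B'$. Then every competitor has the same data as this run at $(0,k)$, for $H<k\le2H$ in case \textup{(a)} and for $0<k\le2H$ in case \textup{(b)}.
\end{proposition}

\begin{proof}
Fix $x_0$ and one of the two cases. We construct a suitable event with failure probability $O(\delta\ell^7)$. A union bound over $x_0$ and the two cases then gives the result. Time always refers to the reference run, and primes refer to a competitor.

\smallskip
\emph{Step 1: types.} Say that a point $z$ is \emph{special} if $U_z$ is within $\delta$ of $q$ or of $1-q$. Otherwise it is of \emph{left}, \emph{holding} or \emph{right} type, according as $U_z<q$, $q<U_z<1-q$ or $U_z>1-q$. If $|a|,|b|\le G$, then $|\pi^\pm(a,b)-q|\le C\beta G\le\delta/2$. With such data, the step at a non-special point is given by its type. With probability $1-O(\delta)$, in every column of $B$:
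\begin{enumerate}[label=(R\arabic*),itemsep=0pt]
\item any $\ell$ consecutive points include one of left type and one of right type;
\item for $k\le4H$, the number of special points at heights $1,\dots,k$ is within $\delta/(\beta\ell)$ of $4\delta k$.
\end{enumerate}

A point $(y,m)$ is \emph{isolated} if $m>2\ell^2$ and, for every $0\le j\le H/2$, the segment $\{y\}\times[m-j,m+j]$ contains at most $j/(2\ell^2)$ special points. In particular it is not special. By the weak type $(1,1)$ maximal inequality, a point with $m>2\ell^2$ fails to be isolated with probability at most $C\delta\ell^2$. A special visit $(x,k)$ of the reference run, with $|x|<W$, is \emph{clean} if both $(x+1,f_x(k))$ and $(x-1,f^*_x(k))$ are isolated, and \emph{unclean} otherwise.

Let $T$ be the first time at which one of the following occurs:
\begin{enumerate}[label=(T\arabic*),itemsep=0pt]
\item a local time in $[-W,W]$ exceeds $3H$;
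\item a local time in $[-2W,2W]$ exceeds $2WH$, or the local time of a site in $[-W,W]$ differs from that of a neighbour by at least $G$;
\item there have been more than $\delta/(\beta\ell)$ unclean visits.
\end{enumerate}
Under (R1), before $T$ each of the maps $f_x,f^*_x$ takes any given value at most $\ell$ times. To count unclean visits it therefore suffices, for each non-isolated point of height at most $3H$, to consider the first $\ell$ visits to each neighbouring column at which this height is the value of $f_x$ or $f^*_x$. Each such visit is special with probability $4\delta$, given the past of the run and the noise in the other columns. The expected count is thus at most
$$C\delta\ell\,W(H\delta\ell^2+\ell^2)\le C\delta^2\ell^6/\beta.$$
So (T3) causes the stop with probability $O(\delta\ell^7)$. The assumptions on the reference run exclude (T2). If the stop is caused by (T1), the local time of $0$ at time $T$ is at least $3H-WG>2H$.

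From now on we condition on the types of all points, and assume (R1) and (R2). At a special visit $z$, the variable $U_z$ is then uniform on a set of measure $4\delta$, given the past.

\smallskip
\emph{Step 2: charges.} For an edge $e=(x,x+1)$ in $[-W,W]$, let
\begin{align*}
J_e(k,m):=\ind\{x_0'>x\}&+\#\{\text{right steps of the competitor from }(x,j),\ j\le k\}\\
&-\#\{\text{left steps of the competitor from }(x+1,j),\ j\le m\}.
\end{align*}
At a given time, let $k$ and $m$ be the heights of the last visits to $x$ and $x+1$ from which the reference run has already stepped, or $0$ if there is none. The \emph{charge} of $e$ is
$$\chi_e:=J_e(k,m)-\ind\{\text{the reference run is to the right of }x\}.$$
The same expression evaluated along the competitor itself vanishes, because crossings of $e$ alternate in direction. In particular $J_e(k,f'_x(k+1))=0$. Since $J_e$ is $1$-Lipschitz in $m$, we have $|\chi_e|\le3G$ up to time $T$. In case (b) all charges are initially $0$.

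Consider a visit $z=(x,k)$ with $|x|<W$, before $T$. We use the subscripts $+$ and $-$ for the edges to the right and to the left of $x$. Write $\pi^\pm=\pi^\pm(a,b)$ for the probabilities of the reference run at $z$, and define
\begin{align*}
I_+(\eps)&:=\ind\{U_z>1-\pi^+-\eps\}-\ind\{U_z>1-\pi^+\},\\
I_-(\eps)&:=\ind\{U_z<\pi^-\}-\ind\{U_z<\pi^--\eps\}.
\end{align*}
The step from $z$ changes $\chi_\pm$ by $I_\pm(\eps_\pm)$, where
$$\eps_+:=\pi^+(a',b')-\pi^+(a,b),\qquad\eps_-:=\pi^-(a,b)-\pi^-(a',b'),$$
and it leaves all other charges unchanged. Nothing changes unless $z$ is special. For given $U_z$, each function $I_\pm$ is nondecreasing, vanishes at $0$ and takes two consecutive integer values. If $z$ is special and $|\eps|\le\delta/2$, its conditional mean is $\eps/(4\delta)$.

The charges determine the data of the competitor as follows. Let $m=f_x(k)$ and $m'=f'_x(k)$. List the heights of the competitor's left steps in column $x+1$ as $\dots<\lambda_0\le m<\lambda_1<\cdots$. In case (b), include the floor $0$ in this list. The height $m'$ belongs to the list, and $J_e(k-1,m')=0$ while $J_e(k-1,m)=\chi_+$. Hence
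\begin{equation}\label{eq:shift}
m'=\lambda_{\chi_+}.
\end{equation}
The mirror statement holds in column $x-1$, with right steps and the index $-\chi_-$.

Suppose that $z$ is clean. The reference run stepped left from the non-special point $(x+1,m)$, so this point has left type. Let $m+d_+(j)$ be the height of the $j$-th point of left type counted from it, $j\in\Z$. Then $d_+$ is increasing, $d_+(0)=0$, and $|d_+(j)|\le\ell|j|$ for $|j|\le3G$. Between $m$ and $m+d_+(j)$, the list $(\lambda_i)$ contains all points of left type above the competitor's floor. By isolation it contains at most $|d_+(j)|/\ell^2$ other points, the floor included. With (R1) and~\eqref{eq:shift}, this gives
$$|m'-m-d_+(\chi_+)|\le|d_+(\chi_+)|/\ell.$$
Thus $b'-b=-(1+o(1))d_+(\chi_+)$. Likewise $a'-a=(1+o(1))d_-(\chi_-)$, where $d_-$ has the same properties as $d_+$. Both functions are determined by the types and the past of the reference run. We have $\partial_b\pi^+=\beta\pi^+(1-\pi^+)$ and $\partial_a\pi^+=-\beta\pi^+\pi^-$, and symmetrically for $\pi^-$. At a clean visit, therefore,
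\begin{equation}\label{eq:linear}
\eps_\pm=-\beta q\bigl[(q+p+o(1))\,d_\pm(\chi_\pm)+(q+o(1))\,d_\mp(\chi_\mp)\bigr].
\end{equation}

\smallskip
\emph{Step 3: a bounding chain.} We construct integers $u_e\le0\le v_e$, evolving with the reference run and not depending on the competitor, such that up to time $T$
\begin{equation}\label{eq:envelope}
u_e\le\chi_e\le v_e\qquad\text{for every competitor.}
\end{equation}
Write $w_e=v_e-u_e$. On the two outermost edges of $[-W,W]$ we keep $-u_e=v_e=3G$. The other edges are called \emph{live}. They start from these same values in case (a), and from $u_e=v_e=0$ in case (b). At each special visit we update the adjacent live edges as follows, and then truncate to $[-3G,3G]$.

At a clean visit, with $\kappa_1=q+2p/3$ and $\kappa_2=q+p/3$, we add
\begin{align*}
I_\pm\bigl(-\beta q[\kappa_1d_\pm(v_\pm)+\kappa_2d_\mp(u_\mp)]\bigr)&\quad\text{to }v_\pm,\\
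I_\pm\bigl(-\beta q[\kappa_1d_\pm(u_\pm)+\kappa_2d_\mp(v_\mp)]\bigr)&\quad\text{to }u_\pm.
\end{align*}
This preserves $u_\pm\le0\le v_\pm$. It also preserves~\eqref{eq:envelope}. Indeed, if $\chi_\pm=v_\pm$, then by~\eqref{eq:linear} the number $\eps_\pm$ is at most the argument of $I_\pm$ in the first line. If $\chi_\pm<v_\pm$, the two increments differ by at most one. The lower bound is treated in the same way.

At an unclean visit, put $\eps:=2\beta\ell(w_++w_-)$. If $U_z$ is within $\eps$ of $\pi^-$ or of $1-\pi^+$, we decrease $u_\pm$ and increase $v_\pm$ by one. Otherwise we do nothing. This preserves~\eqref{eq:envelope} provided that $|\eps_\pm|\le\eps$. By symmetry it suffices to show that
\begin{equation}\label{eq:unclean}
|m'-m|\le2\ell w_+.
\end{equation}
If $w_+\ge1$, this follows from~\eqref{eq:shift} and (R1). Suppose that $w_+=0$ and $m'\ne m$. Then $\chi_+=0$, and by~\eqref{eq:shift} the height $m$ is not in the list $(\lambda_i)$.

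If $m=0$, we are therefore in case (a). The site $x+1$ has not been visited, and all earlier special visits to $x$ were unclean. So $w_+$ still equals $6G$, a contradiction.

If $m\ge1$, then at $z_1=(x+1,m)$ the reference run stepped left and the competitor did not. So $z_1$ is special, and the charge changed there. Let $k_0=f^*_{x+1}(m)$. The reference run made no right step from $x$ at heights strictly between $k_0$ and $k$, so $k-k_0\le\ell$. Since $(x,k)$ is special, $(x,k_0)$ is not isolated, and $z_1$ was unclean. After that visit the interval $[u_+,v_+]$ contained both the old and the new charge, so its width was positive. All later updates of this edge took place at visits to $x$ at which $f_x$ had the value $m$. These were unclean because $z_1$ is special. Hence $w_+>0$, again a contradiction. This proves~\eqref{eq:unclean} and, by induction, \eqref{eq:envelope}.

\smallskip
\emph{Step 4: contraction.} Let $\nu_x$ be the number of special visits to $x$ completed so far. For $e=(x,x+1)$, define
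$$\gamma:=\frac{\beta pq}{24\delta},\qquad\theta_e:=\exp\Bigl(\gamma(\nu_x+\nu_{x+1})-\frac{p|x|}8\Bigr),\qquad\Phi:=\sum_{e\text{ live}}\theta_ew_e.$$
By (R2), before $T$ we have $\gamma\nu_x\le C\ell$ and $\gamma|\nu_{x+1}-\nu_{x-1}|\le C(\beta G+1/\ell)$. In particular the weights of adjacent edges differ by a factor of at most $1+p/6$.

Consider a special visit at which both adjacent edges are live. If it is clean, put $D_\pm=d_\pm(v_\pm)-d_\pm(u_\pm)\ge w_\pm$. The arguments of $I_\pm$ in Step~3 are $O(\beta\ell G)$, hence at most $\delta/2$ in absolute value. So the mean change of $w_\pm$ is at most
$$\frac{\beta q}{4\delta}\bigl(-\kappa_1D_\pm+\kappa_2D_\mp\bigr).$$
Since $\kappa_1-(1+p/6)\kappa_2\ge p/6$, the mean of $\theta_+w_++\theta_-w_-$, computed with the old weights, is multiplied by at most $1-\gamma$. Both weights are then multiplied by $e^\gamma$. Thus the mean of $\Phi$ does not increase.

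If the visit is unclean, the intervals are enlarged with probability at most $\eps/\delta$, so the mean of $\Phi$ is multiplied by at most $1+C\beta\ell/\delta$. By (T3), the product of these factors up to $T$ is bounded by a constant.

Finally, the visits to $\pm(W-1)$ increase $\Phi$ in total by at most $CHGe^{C\ell-pW/9}\le e^{-c\ell^2}$. Divide $\Phi$ by the product of the factors accumulated at unclean visits, and add the unused part of this allowance $e^{-c\ell^2}$. The result is a nonnegative supermartingale up to $T$. Therefore
$$\PP\Bigl(\sup_{n\le T}\Phi_n\ge A\Bigr)\le C\,\frac{\Phi_0+e^{-c\ell^2}}A.$$
In case (a), $\Phi_0\le CG$, and the two edges at $0$ have weights at least $e^{c\ell}$ once the local time of $0$ has reached $H/2$. In case (b), $\Phi_0=0$, and these weights are always at least $e^{-1}$. With probability $1-O(\delta)$, both edges at $0$ therefore have width $0$ until $T$, starting from local time $H/2$ in case (a) and from time $0$ in case (b).

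Let $(0,k)$ be as in the statement, and let $m=f_0(k)$. If $m\ge1$, the visit $(1,m)$ occurred when the local time of $0$ was at least $k-\ell$. The charge did not change there, so the competitor also stepped left from $(1,m)$. If $m=0$, we are in case (b). Either way $\lambda_0=m$, and~\eqref{eq:shift} gives $f'_0(k)=f_0(k)$. The same argument applies to $f_0^*$. All the events we have used are determined by the noise in $B'$.
\end{proof}

\subsection{Disagreement percolation}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Part (i) follows from Lemma~\ref{lem:spike} by a union bound.

For (ii) and (iii), tile $\Z^2$ by \emph{cells} of width $W$ and height $WH$, and measure distances between cells in the sup norm on the lattice of cells. A cell is \emph{defective} if the union of the cells within distance $5$ is not typical, or if the translate of $\mathcal B$ by $(x,jH)$ fails for some $(x,jH)$, $j\in\Z$, in a cell within distance $1$. By the Dvoretzky--Kiefer--Wolfowitz inequality and Proposition~\ref{prop:block}, this has probability $o(1)$.

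Define the \emph{radius} of a cell as the maximum of the indicator that it is defective and of the numbers $\lceil D/(WH)\rceil$, over all $D\ge H/4$ such that $U_z\in\mathcal E_D$ for some $z$ in the cell. The radii have a range of dependence bounded by an absolute constant. A radius is at least $j\ge1$ with probability at most $\alpha^j$, where $\alpha=o(1)$. A cell is \emph{bad} if it lies within distance $20j$ of a cell of radius $j\ge1$, and \emph{good} otherwise.

Connected sets of bad cells have exponential tails. Indeed, a path of bad cells from a given cell to distance $n$ yields a sequence of distinct cells with positive radii $j_1,\dots,j_i$ such that $\sum j_l\ge n/50$. The first is within distance $20j_1$ of the given cell, and consecutive ones are within distance $21(j_l+j_{l+1})$. For given radii there are at most $\prod Cj_l^4$ such sequences. By finite range dependence, each has probability at most $\alpha^{c\sum j_l}$. For small $\alpha$ the total is at most $Ce^{-cn}$.

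Now take two runs as in (ii) or (iii), and call a visit \emph{discrepant} if their data there differ. We consider visits within distance $r-3WH$ of $z$, and make two observations.

First, a discrepant visit $(y,l)$ lies in a bad cell. Suppose that its cell is good. By Lemma~\ref{lem:spike}, no run has a gradient $\ge H$ in the cells within distance $5$. Lemma~\ref{lem:ladder} then provides the gradient bounds required in Proposition~\ref{prop:block}, for the reference runs as well as for our two runs. In the situation (iii) with $l\le2H$, apply case (b) translated by $(y,0)$. Otherwise apply case (a) translated by $(y,jH)$, where $H<l-jH\le2H$. Both runs have the data of the same reference run at $(y,l)$, so this visit is not discrepant.

Second, a discrepant visit $(y,l)$ is joined through bad cells to another discrepant visit, which the first run makes earlier. Suppose, by symmetry, that $f_y(l)\ne f'_y(l)$. If $(y,l-1)$ is a discrepant visit, we are done. If it is a visit and is not discrepant, both runs take the same step from it. This must be a right step, since otherwise $f_y(l)=f_y(l-1)=f'_y(l-1)=f'_y(l)$. In each run, $f_y(l)$ is then the height of the first left step in column $y+1$ above $f_y(l-1)$. The same description holds if $l=1$ in (iii): both runs must start to the right of $y$, since otherwise $f_y(1)=f'_y(1)=0$.

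Hence the two runs take different steps from some $(y+1,j)$ with $f_y(l-1)<j\le f_y(l)$. This visit is discrepant. The first run makes it before $(y,l)$, at a time when the local time of $y$ is $l-1$. If $|j-l+1|<H$, the two visits lie in equal or adjacent cells. Otherwise the first run has the gradient $|j-l+1|\ge H$ at $(y+1,j)$, and by Lemma~\ref{lem:spike} all cells between the two visits are bad.

If $z$ is discrepant, we iterate the second observation. The resulting sequence goes backwards in the time of the first run, so it must leave the region considered. Thus the cell of $z$ is joined by bad cells to distance $r/(WH)-C$, an event whose probability decays exponentially in $r$.
\end{proof}

\appendix

\section{Gradient estimates}\label{app:grad}

In this appendix $L$ denotes the local time of the run under consideration.

\begin{proof}[Proof of Lemma~\ref{lem:spike}]
Call a step \emph{$D$-steep} if the local time of its target exceeds by at least $D$ that of another available target, the current site included. A $D$-steep left or right step from $z$ forces $U_z$ to be within $Ce^{-\beta D}$ of $0$ or $1$. For a $D$-steep holding step we have $\max(a,b)\ge D$. The interval $[\pi^-,1-\pi^+]$ then has length at most $Ce^{-\beta D}$, and it contains both $U_z$ and $1/(1+e^{\beta(b-a)})$. In all cases $U_z$ lies in the $Ce^{-\beta D}$-neighbourhood $\mathcal E_D$ of the set $\{1/(1+e^{\beta j}):j\in\Z,\ |j|\le D\}$. Its measure is at most $CDe^{-\beta D}\le e^{-\beta D/2}$ for $D\ge H/4$.

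By symmetry, suppose that at some time $L(y)=k_0$ and $L(y+1)=k_0+D_0$, where $x\in\{y,y+1\}$. Put $D_1=\lfloor D_0/3\rfloor$ and $m=k_0+2D_1+1$. The visits $(y+1,m)$ and $(y+1,m+1)$ have taken place, and $L(y)\le k_0$ at both. There are three cases.
\begin{itemize}[itemsep=0pt,left=4pt]
\item One of them is entered from a site of local time $j\le k_0+D_1$. This step is $D$-steep with $D=k_0+2D_1-j\ge D_1$, and it is made at height $j$.
\item One of them is entered by holding. This step is $D_1$-steep, by comparison with $y$.
\item Both are entered from $y+2$, with $L(y+2)>k_0+D_1$. Then the step from $(y+1,m)$ goes to $y+2$, and it is $D_1$-steep by comparison with $y$.
\end{itemize}
In each case there is a $D$-steep step with $D\ge D_0/4$, made from one of the columns $y,y+1,y+2$ at a height within $3D$ of $k_0$. Since $|k-k_0|\le D_0\le4D$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
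Let $\kappa=\kappa(p)$ be a small constant. Suppose that the run has a gradient $D\in[G,H)$ at a point in the central half of the rectangle, and put $\Delta=\kappa\min(D,1/\beta)$. We claim that it has a gradient at least $D+\Delta$ within one column and $3H$ rows of that point. Starting from $(y,k)$, at most $C\ell\ll W$ applications of the claim would produce a gradient $\ge H$. So the claim implies the lemma.

Suppose that the claim fails. By symmetry, assume that $\xi:=L(x+1)-L(x)$ equals $D$ at time $n$, where the given point lies in column $x$ or $x+1$. Let $n'<n$ be the largest time such that either $\xi\le D-\Delta$ at time $n'$, or the run spends $H$ of the times in $[n',n)$ in $\{x,x+1\}$. It exists because initially $\xi\le1$. Throughout $[n',n]$ we have $D-\Delta-1\le\xi<D+\Delta$, and the differences across the two adjacent edges are smaller than $D+\Delta$ in absolute value.

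Put $t=\beta(D-\Delta-1)$ and $t'=\beta(2\Delta+1)$. During $[n',n)$, the probability of a right step from $x$ is at most $\pi_1$, and that of a left step from $x+1$ is at least $\pi_2$, where
$$\frac1{\pi_1}=1+\frac pqe^{t}+e^{-t'},\qquad\frac1{\pi_2}=1+\frac pqe^{-t}+e^{t'}.$$
We have $t'\le4\kappa\min(t,1)$. For small $\kappa$ this gives $\pi_2\ge c$ and
$$\pi_2-\pi_1=2\pi_1\pi_2\Bigl(\frac pq\sinh t-\sinh t'\Bigr)\ge c\min(t,1)\ge c\beta\Delta.$$
Let $n_1$ and $n_2$ be the numbers of times in $[n',n)$ spent at $x$ and at $x+1$. Crossings of the edge alternate in direction, so typicality gives
\begin{equation}\label{eq:balance}
\pi_2(n_2-n_1)+(\pi_2-\pi_1)n_1=\pi_2n_2-\pi_1n_1\le2\ell\sqrt H+1=o(\Delta).
\end{equation}
The increment of $\xi$ over $[n',n]$ differs from $n_2-n_1$ by at most $2$. If $\xi\le D-\Delta$ at time $n'$, then $n_2-n_1\ge\Delta-2$, contradicting~\eqref{eq:balance}. Otherwise $|n_2-n_1|\le\Delta+2$ and $n_1+n_2=H$, so $n_1\ge H/3$. The left side of~\eqref{eq:balance} is then at least $c\ell\Delta-\Delta-2$, again a contradiction.
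\end{proof}

\end{document}
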